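# Dot products and pinned distances in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ points in the plane determine $n^{1-o(1)}$ distinct dot products, even with one of the two points fixed. This settles the exponent in the Erdős-type dot product problem, where previous exponents were slightly above $2/3$. We also obtain the sharp exponents for the expanders $A(A+A)$ and $AA+AA$. For distances, we show that among any $m$ pins, $2\le m\le n$, one determines at least $\sqrt{mn}\,e^{-O(\sqrt{\log m})}$ distances to a given $n$-point set. This is sharp up to the exponential factor.

## 1. Results

Elekes and Sharir [ES] reduced the distinct distances problem to an incidence problem, and Guth and Katz [GK] completed their programme with the bound $\Omega(n/\log n)$. We treat two closely related problems that this approach has not reached. Throughout, $c_0$ and the constants implied by $\lesssim$ and $O(\cdot)$ are absolute.

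### Dot products

It is conjectured that $n$ points in the plane determine $n^{1-o(1)}$ dot products. The square grid determines $O(n)$. The Szemerédi–Trotter theorem gives $\Omega(n^{2/3})$, and an attempt to reach $n/\log n$ through the Elekes–Sharir framework did not succeed (see [IRR]). Hanson, Roche-Newton and Senger [HRS] obtained the exponent $\frac23+\frac1{2739}$, and Kokkinos [K] obtained $\frac23+\frac7{1425}$. See also the recent work of Lu [L]. We prove the conjecture.

**Theorem 1.** Let $\omega$ be a nondegenerate bilinear form on $\mathbb C^2$. Let $P\subset\mathbb C^2$ consist of $n$ points, not all on one line through the origin. Then some $p\in P$ satisfies
$$|\{\omega(p,q):q\in P\}|\ \ge\ n\exp\!\big(-c_0(\log n)^{43/44}\big).$$

For the real dot product the excluded case is trivial. Taking $\omega=\det$ gives the corresponding result for areas of triangles with a vertex at the origin.

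**Theorem 2.** Let $A,S\subset\mathbb C$ and $\emptyset\ne W\subset\mathbb C\setminus\{0\}$ be finite, with $|S|\ge|A|\ge2$. Then some $s\in S$ satisfies
$$|W\cdot(A-s)|\ \ge\ |W||A|\exp\!\big(-c_0(\log(|W||A|))^{43/44}\big).$$
Consequently $A(A+A)$, $A(A-A)$ and $AA+AA$ have size at least $|A|^{2-o(1)}$. For fixed $j$, the $j$-fold product sets of $A+A$ and of $A-A$ have size at least $|A|^{j-o(1)}$. Moreover,
$$|A+A|\,|AA|^2\ \ge\ |A|^{4-o(1)}.$$

Arithmetic progressions show that the exponents $2$ and $j$ are sharp, and geometric progressions do so for $4$. The earlier exponents for $A(A+A)$ known to me are slightly above $3/2$; see [MRS]. The case $j=2$ over $\mathbb R$ is due to Roche-Newton and Rudnev [RR]. In contrast, $|AA+A|$ can be at most $|A|^{2-c}$ for a fixed $c>0$ [RSW].

### Pinned distances

Let $D(x,Y)$ be the number of distinct distances from $x$ to $Y$. Katz and Tardos [KT] showed that every $n$-point set $P$ has a point with $D(x,P)\gtrsim n^{0.8641}$. OpenAI [O] recently proved that, for fixed $\eta>0$, all but $o(n)$ points have $D(x,P)\ge n^{1-\eta}$. That proof gives no rate. For $m\ge2$ pins and $n$ points, Mathialagan [M] proved the pinned bound $\Omega(\sqrt{mn})$ when $m\le n^{1/3}$.

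**Theorem 3.** If $X,Y\subset\mathbb R^2$ and $2\le m=|X|\le n=|Y|$, then some $x\in X$ satisfies
$$D(x,Y)\ \ge\ \sqrt{mn}\,\exp\!\big(-c_0\sqrt{\log m}\big).$$

Thus every $n$-point set has a point with $ne^{-O(\sqrt{\log n})}$ distances. For fixed $0<\eta<1/2$, at most $n^{1-2\eta+o(1)}$ of its points have fewer than $n^{1-\eta}$ distances.

These exponents are sharp, by Elekes's circle grid (see [M]). Take the pins $(i,0)$, $1\le i\le m$, and the $n=ms^2$ points $(a,\sqrt{b-a^2})$ with integers $1\le a\le s$ and $s^2<b\le s^2+ms$. Each pin has at most $3ms=3\sqrt{mn}$ distances to these points.

We do not improve the unpinned bound of [GK].

### Method and credit

The arithmetic framework comes from [O]. We use its idea of turning the product formula into an additive identity for overlaps, and of deducing a variance estimate. Lemmas 10 and 12 and the comparison in §7.1 are modelled on steps of that paper.

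There are three new ingredients.

- An entropy potential for bipartite systems with multiplicities gives explicit bounds and forces an expansion property.
- A two-sided martingale argument handles arbitrary multiplicative weights. This is what dot products require.
- A Möbius-invariant measure and a determinant inequality replace the compactness argument.

No result of [O] is assumed.

## 2. A theorem on fibres

Write points of $\mathbb C^2$ as $p=(z_p,w_p)$, and put
$$d(x,y)=(z_y-z_x)(w_y-w_x).$$
A *system* is a pair of nonempty finite sets $X,Y\subset\mathbb C^2$, with $d\ne0$ throughout $X\times Y$, of one of two types:

- **(E)** $w_p=\overline{z_p}$ for all $p\in X\cup Y$. Here $d$ is squared Euclidean distance.
- **(M)** $w_x=0$ for all $x\in X$. Here $d(x,y)=w_y(z_y-z_x)$.

The *fibre* of $(x,y)$ is $F(x,y)=\{y'\in Y:d(x,y')=d(x,y)\}$, and $k(x,y)$ is its size. The coordinate $z$ is injective on $X$ and on each fibre, and $z(X)\cap z(Y)=\emptyset$.

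Let $\nu(y)=|\{y'\in Y:z_{y'}=z_y\}|$. The system is *balanced* if $|Y|\le\nu(y)|X|$ for every $y$. Fix $\varepsilon=10^{-3}$.

**Theorem 4.** Let $(X,Y)$ be balanced and put $L=\log(3|X||Y|)$. Suppose that $k(x,y)\ge e^B$ for at least a fraction $1-\varepsilon$ of the pairs. Then $B\lesssim L^{1/2}$ in type (E), and $B\lesssim L^{43/44}$ in type (M).

Take $B$ to be a large constant multiple of the relevant power of $L$. Then at least $\varepsilon|X||Y|$ pairs have $k<e^B$. Since $|d(x,Y)|=\sum_y1/k(x,y)$, we get
$$\frac1{|X|}\sum_{x\in X}|d(x,Y)|\ \ge\ \varepsilon|Y|e^{-B}.\tag{1}$$

**Proof of Theorem 1.** By dyadic pigeonholing there are $M$ lines through the origin, each containing at least $\nu$ nonzero points of $P$, with $M\nu\gtrsim n/\log n$. If $M=1$, some $\omega(p,\cdot)$ is nonzero on that line, and it takes at least $\nu$ values.

Otherwise choose $\lfloor M/2\rfloor$ nonzero points $p\in P$ on distinct lines. The kernels of the forms $\omega(p,\cdot)$ are distinct. Choose $\lfloor M/2\rfloor$ of our lines that are not among these kernels, and $\nu$ nonzero points $q\in P$ on each. In generic linear coordinates we have $q=(w,wz)$ and $\omega(p,q)=c_pw(z-z_p)$, with $c_p\ne0$. The points $(z_p,0)$ and $(z,w)$ form a balanced system of type (M). Apply (1). ∎

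**Proof of Theorem 2.** Choose disjoint sets $S'\subset S$ and $A'\subset A$ of size $\lfloor|A|/2\rfloor$. Apply (1) to $X=S'\times\{0\}$ and $Y=A'\times W$. Taking $S=\pm A$, and iterating for the $j$-fold products, gives everything except the last inequality.

For that, assume $0\notin A$, put $n=|A|$, and take $S=-A$ and $W=A$. Theorem 4 gives a set $T$ of $\gtrsim n^3$ triples $(a,b,c)\in A^3$ on which $c(a+b)$ takes each value at most $n^{1+o(1)}$ times. Put $f_1=(a+b,c)$ and $f_2=(ca,cb)$.

By Hölder's inequality, at least $|T|^3/(|f_1(T)||f_2(T)|)$ triples $(t',t,t'')\in T^3$ satisfy $f_1(t')=f_1(t)$ and $f_2(t)=f_2(t'')$. Here $t',t''$ determine $t$, and they share the same value of $c(a+b)$. Hence
$$\frac{|T|^3}{n|A+A||AA|^2}\le|T|\,n^{1+o(1)}.\qquad∎$$

**Proof of Theorem 3.** If $m<4$, use the fact that two distinct circles meet in at most two points. Otherwise, by halving $X$ and deleting the retained pins from $Y$, we may assume that $X\cap Y=\emptyset$.

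Put $r=n/m$. Polynomial partitioning [GK, Theorem 4.1] gives a nonzero polynomial $f$ of degree $O(\sqrt r)$ such that each component of $\mathbb R^2\setminus Z(f)$ contains at most $m$ points of $Y$.

Suppose that at least half of $Y$ lies off $Z(f)$. Apply (1), in type (E), to $X$ and the points of each component, and sum. By Bézout's theorem a circle meets $O(\sqrt r)$ components. So some $x$ has $\sqrt r\,D(x,Y)\gtrsim ne^{-O(\sqrt{\log m})}$.

Otherwise, take distinct $x_1,x_2\in X$. Obtain $f_j$ from $f$ by removing all factors that define circles centred at $x_j$. Then $Z(f)=Z(f_1)\cup Z(f_2)$, so some $Z(f_j)$ contains at least $n/4$ points of $Y$. Each circle about $x_j$ contains $O(\sqrt r)$ of them. Thus $D(x_j,Y)\gtrsim\sqrt{mn}$. ∎

The rest of the paper proves Theorem 4. We may assume that $B$ exceeds a large absolute constant.

We may also assume that all coordinates lie in a number field $K$. Indeed, only finitely many polynomial equations and inequations over $\mathbb Q$ matter. In type (M) we use the Nullstellensatz. In type (E) we use transfer to the real algebraic numbers, and take $K$ stable under complex conjugation. No estimate will depend on $K$.

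## 3. An extremal system

Put
$$\lambda=\varepsilon B/L\le\varepsilon,\qquad\gamma=e^{-B/4}.$$
For any subsystem, with $k$ and $\nu$ computed within that subsystem, define
$$g(x,y)=\min(\log k(x,y),B)-\log\Big(1+\frac{|Y|}{\nu(y)|X|}\Big).$$
We call the subtracted term the *penalty*. Let $\Phi(X,Y)$ be the average of $g$.

Replace $(X,Y)$ by a subsystem maximizing $\Phi(X,Y)-\lambda\log(|X||Y|)$, keeping $B,L,\lambda$ fixed. It need not be balanced. Comparison with the original system gives
$$\Phi:=\Phi(X,Y)\ge(1-2\varepsilon)B-1.$$

From now on, $\mathbb E$ refers to independent uniform $x\in X$ and $y\in Y$. Let $\alpha,\beta$ be the laws of $z_x,z_y$. Call $(x,y)$ *rich* if $k(x,y)\ge e^{B/2}=\gamma^{-2}$. We write $\operatorname{Ent}$ for Shannon entropy.

**Lemma 5.**

(a) We have $|X|,|Y|\ge\gamma^{-2}$. Every row average and every column average of $g$ is at least $\Phi-2$.

(b) In each row and each column, at most a fraction $5\varepsilon$ of the pairs are not rich. All atoms of $\alpha$ and $\beta$ are at most $2\gamma^2$.

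(c) Let $y'$ be uniform in $F(x,y)$. If $\varphi:Y\to\mathbb R$ has median $0$, then
$$\mathbb E|\varphi(y)|\lesssim\lambda^{-2}\,\mathbb E|\varphi(y)-\varphi(y')|.$$

*Proof.* (a) Clearly $\Phi\le\log|Y|$. Also
$$\mathbb E\log k=\operatorname{Ent}(z_y\mid x,d)\le\operatorname{Ent}(z_y)=\mathbb E\log(|Y|/\nu(y)),$$
so $\Phi\le\log|X|$. This gives the size bounds.

Deleting a point cannot increase $\Phi$. Deleting one $x$ raises each penalty by at most $1/(|X|-1)$, so its row average is at least $\Phi-1$.

Deleting one $y$ lowers the sum of the remaining entries in any row by at most
$$(k-1)\log\tfrac{k}{k-1}+(\nu-1)\log\tfrac{\nu}{\nu-1}\le2.$$
So its column average is at least $\Phi-2$.

(b) We have $g\le B$ always, and $g\le B/2$ on pairs that are not rich. With (a), this gives the first claim. Since $z$ is injective on fibres,
$$\beta(\{s\})/2\le\Pr(z_y=s,\ (x,y)\text{ rich})\le\gamma^2.$$

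(c) Split $Y$ into nonempty parts $Y_1,Y_2$ of proportions $b_1,b_2$. Let $\xi$ be the index of the part containing $y$. The mean penalty equals
$$\sum_s\beta(\{s\})\log\Big(1+\frac1{\beta(\{s\})|X|}\Big),$$
which is concave in $\beta$. Together with maximality, this gives
$$\Phi-\operatorname{Ent}(\xi\mid x,d)\le\sum_ib_i\Phi(X,Y_i)\le\Phi-\lambda\operatorname{Ent}(\xi).$$

Let $f$ be the proportion of $F(x,y)$ lying in $Y_1$. Put $a=\mathbb E\min(f,1-f)$ and $b=\min(b_1,b_2)$, so that $a\le b\le1/2$. Concavity of binary entropy gives $a\log(1/a)\gtrsim\lambda b\log(1/b)$. Since $\log(1/a)/\log(1/b)\lesssim\sqrt{b/a}$, we get $a\gtrsim\lambda^2b$.

The probability that $y,y'$ lie in different parts is $2\mathbb Ef(1-f)\ge a$. Apply this to the level sets $\{\varphi>t\}$ and integrate over $t$. ∎

Let $\mathbb E_*$ denote expectation over a uniform rich pair. Let $\mu_F$ be the uniform measure on $z(F(x,y))$. Let $\mu_N$ be the uniform measure on $z(N(y))$, where $N(y)$ is the set of rich partners of $y$.

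Under $\mathbb E_*$, the law of $z_y$ given $(x,F)$ is $\mu_F$, and the law of $z_x$ given $y$ is $\mu_N$. We have $\mathbb E_*\le2\mathbb E$ on nonnegative functions, and
$$\mu_N\le2\alpha,\qquad(1-5\varepsilon)\beta\le\mathbb E_*\mu_F\le2\beta.\tag{2}$$

## 4. Walls and overlaps

For each place $v$ of $K$, let $|\cdot|_v$ extend the standard absolute value on $\mathbb Q$, and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Then
$$\sum_vn_v\log|a|_v=0\quad(a\in K^\times),\qquad\sum_{v\mid\infty}n_v=1.$$
Let $\kappa_v$ be $0$ at finite places and a sufficiently large absolute constant at infinite places.

A *wall* at $v$ is the partition of $K\cup\{\infty\}$ given by a closed disc and its complement. Define a measure $m_v$ on walls as follows.

- At a finite place, every disc of positive radius in $K_v$ has mass $-\log|\varpi|_v$, where $\varpi$ is a uniformizer. We regard this mass as an interval, so that it can be subdivided.
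- At an infinite place, embed $K$ in $\mathbb C$. Give discs with centre $c$ and radius $\rho$ the measure $d^2c\,d\rho/(\pi\rho^3)$.

Both measures are Möbius invariant. This is clear for affine maps. At a finite place, $z\mapsto1/z$ permutes the walls. At an infinite place it sends $(c,\rho)$ to $(\bar c/q,\rho/|q|)$, where $q=|c|^2-\rho^2$, and the Jacobian is $|q|^{-3}$.

Put $m=\sum_vn_vm_v$. Write $ab|a'b'$ for the set of walls separating $\{a,b\}$ from $\{a',b'\}$, and put
$$[a,a';b,b']=\frac{(a-b)(a'-b')}{(a-b')(a'-b)}.$$

**Lemma 6.** For distinct $a,a',b,b'\in K\cup\{\infty\}$,
$$m_v(ab|a'b')-m_v(ab'|a'b)=-\log|[a,a';b,b']|_v,\tag{3}$$
$$m_v(ab|a'b')\le\big|\log|[a,a';b,b']|_v\big|+\kappa_v.\tag{4}$$

*Proof.* By invariance take $b'=\infty$. At a finite place the discs containing $b$ are nested. So one of the two measures vanishes, and counting radii gives both claims.

At an infinite place, a disc containing $a,b$ but not $a'$ has $\rho\ge|a-b|/2$. Its centre lies in a region of area $O(\rho|a-a'|)$. The two measures in (3) are therefore $O(|a-a'|/|a-b|)$ and $O(|a-a'|/|a'-b|)$, and one of them is $O(1)$.

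The centres of the discs of radius $\rho$ containing $a,b$ fill an area $\pi\rho^2G(|a-b|/\rho)$, where $G(s)=1-O(s)$ and $G(s)=0$ for $s\ge2$. So those discs with $\rho\le T$ have measure $\log(T/|a-b|)+\text{const}+o(1)$ as $T\to\infty$. Subtracting the same expression for $a',b$ gives (3), and (4) follows. ∎

The *cell* $C$ of a wall is its side with $\alpha(C)\le1/2$. In a tie, take the side not containing $\infty$. We regard $m_v$ and $m$ as measures on cells. For $a\ne b$, define the *overlaps*
$$o_v(a,b)=m_v\{C:a,b\in C\},\qquad o=\sum_vn_vo_v.$$
These are finite by (4), since each cell omits at least two points of $z(X)$. Let $o_v^\tau(a,b)$ be the contribution of the cells with $\alpha(C)<\tau$.

For a function $\psi$ of two variables, write
$$\Delta\psi=\psi(a,b)+\psi(a',b')-\psi(a,b')-\psi(a',b).$$
For four distinct points, (3) says that
$$\Delta o_v=\int(1_C(a)-1_C(a'))(1_C(b)-1_C(b'))\,dm_v=-\log|[a,a';b,b']|_v.\tag{5}$$
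The product formula gives $\Delta o=0$. Hence $h(a)=\frac12(o(a,b)+o(a,c)-o(b,c))$ does not depend on the choice of distinct $b,c\ne a$, and
$$o(a,b)=h(a)+h(b)\qquad(a\ne b).\tag{6}$$

In statements about walls and overlaps we write $x,y$ for $z_x,z_y$. In integrals over cells we write $\alpha$ for $\alpha(C)$, and likewise for other measures.

Let $\Pi$ be the measure on triples $(x,y,C)$ obtained from the uniform probability on $X\times Y$ and from $m$, by restricting to $x,y\in C$. Its total mass is
$$H=\mathbb E\,o(x,y)=\int\alpha\beta\,dm.$$

Since $o\ge0$, at most one point has $h<0$, and $|h|$ is smallest at that point. The atoms of $\alpha,\beta$ are at most $1/4$, so
$$\mathbb E|h(x)|+\mathbb E|h(y)|\le2H.\tag{7}$$
Thus, for any jointly distributed points $a,b$ whose laws are each at most $2(\alpha+\beta)$,
$$\mathbb E[o(a,b);\,a\ne b]\lesssim H.\tag{8}$$

For a uniform measure $\mu$, let $\mu^{(2)}(C)$ be the probability that two points sampled without replacement both lie in $C$. If $C$ contains at least two points of the support, then $\mu(C)^2\le2\mu^{(2)}(C)$. So for $t\ge2\gamma^2$, (8) gives
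$$\int_{\alpha\ge t}\alpha^2\,dm\lesssim H,\qquad\mathbb E_*\,m\{\max(\alpha,\mu_F)\ge t\}\lesssim H/t^2.\tag{9}$$

Take independent uniform $x,x'\in X$ and $y,y'\in Y$. Call the quadruple *good* if its four $z$-coordinates are distinct and all four pairs in $\{x,x'\}\times\{y,y'\}$ are rich. With $\Delta$ taken at this quadruple, define
$$R=\sum_vn_v\,\mathbb E\big[|\Delta o_v|;\ \text{good}\big].$$
The proof will end by comparing lower and upper bounds for $R$. The following first bound is a variant of a height inequality of Beukers and Zagier [BZ].

**Lemma 7.** We have $1\lesssim R\le4H$.

*Proof.* The upper bound is the triangle inequality. For six distinct elements $a_1,a_2,a_3,b_1,b_2,b_3$ of $K$, put
$$u_{ij}=\frac{(a_i-b_j)(a_1-b_1)}{(a_i-b_1)(a_1-b_j)},\qquad\ell_v=\sum_{i,j\ge2}\big|\log|u_{ij}|_v\big|.$$
The first row and column of $(u_{ij})$ consist of ones. We have $\det(u_{ij})=0$, because $(a_i-b_j)$ has rank at most two. On the other hand $J=\det(1/u_{ij})\ne0$, by Cauchy's determinant formula.

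At a finite place, $\log|J|_v\le\ell_v$. At an infinite place, each of the six terms $t$ of $\det(u_{ij})$ satisfies $|1/t-\bar t|\le2\sinh\ell_v$. So $|J|_v\le12\ell_ve^{\ell_v}$, and hence $\log|J|_v\le13\ell_v-1$. The product formula gives $\sum_vn_v\ell_v\ge1/13$.

Now sample three points of $X$ and three of $Y$. With probability at least $1/2$, their $z$-coordinates are distinct and all nine pairs are rich. By (5), $4R\ge1/26$. ∎

## 5. Fibres in small cells

**Lemma 8.** Fix a place $v$, a point $a\in K$, and numbers $0<\tau\le1/2$ and $t\ge0$.

(a) There is a set $\mathcal T$ of cells with $m_v(\mathcal T)\le t+\kappa_v$ such that, for every $b\ne a$,
$$m_v\{C\notin\mathcal T:\ a,b\in C,\ \alpha(C)<\tau\}\le(o_v^\tau(a,b)-t)_++\kappa_v.$$

(b) If $a\notin z(X)$, then $\mathbb E_x\min(o_v^\tau(a,x),t)\le\tau(t+\kappa_v)$.

*Proof.* Move $a$ to $\infty$ by a Möbius map. The cells in question are the complements of the *heavy* discs, namely those with $\alpha(D)>1-\tau$. Any two heavy discs meet. If there are none, the lemma is trivial. Otherwise let $D_0$ be one of least radius.

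At a finite place, the heavy discs form a chain starting at $D_0$. Those omitting $b$ form an initial segment. For (a), let $\mathcal T$ be the initial segment of measure $t$.

At an infinite place, normalize $D_0$ to be the unit disc. Every disc containing $D_0$ is heavy. The other heavy discs have $\rho\ge1$ and $\rho-1\le|c|\le\rho+1$, so their total measure is at most $4$.

The discs containing $D_0$ have density $(1-1/\rho)^2$ with respect to $d\rho/\rho$, for $\rho\ge1$. All of them omit $b$ when $2\rho<|b|$. For every $\rho$, those omitting $b$ have density $O(|b|/\rho)$. Hence, for each $s\ge0$, the heavy discs of radius at least $e^s$ that omit $b$ have measure
$$(\log^+|b|-s)_++O(1).$$
Let $\mathcal T$ correspond to the heavy discs of radius less than $e^t$. The cases $s=0$ and $s=t$ prove (a).

For (b), the event $x\notin D_0$ has probability less than $\tau$. If $x\in D_0$, only heavy discs not containing $D_0$ contribute. These have total measure at most $\kappa_v$, and each omits $x$ with probability less than $\tau$. ∎

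Put
$$\Lambda=1\ \text{ in type (E)},\qquad\Lambda=\lambda^{-2}\ \text{ in type (M)}.$$

In type (E), let $\bar v$ be the place with $|a|_{\bar v}=|\bar a|_v$. Inversion in the circle containing a fibre is the map
$$z\mapsto z_x+\frac{d(x,y)}{\bar z-\overline{z_x}}.\tag{10}$$
It fixes the fibre pointwise, exchanges $z_x$ and $\infty$, and carries $m_v$ to $m_{\bar v}$ as measures on walls.

**Lemma 9.** There are functions $\varphi_v(x,y)$ and $p_v(y)\ge0$ with the following properties. For fixed $x$, the sum $o_v+\varphi_v$ is constant on each fibre. Moreover,
$$\varphi_v(x,y)\ge-p_v(y),\qquad\sum_vn_v\,\mathbb E(|\varphi_v|+p_v)\lesssim\Lambda H.$$
In type (M), $\varphi_v$ depends only on $y$.

*Proof.* By (5), for fixed $x$ the quantity
$$o_v(x,y)-o_v(\infty,y)+\log|z_y-z_x|_v$$
does not depend on $y$.

In type (M), let $\varphi_v(y)$ be $-\log|w_y|_v-o_v(\infty,y)$ minus its median, and let $p_v=|\varphi_v|$. Then $o_v+\varphi_v$ is constant on fibres. So for $y'\in F(x,y)$,
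$$|\varphi_v(y)-\varphi_v(y')|\le o_v(x,y)+o_v(x,y').$$
Apply Lemma 5(c) and sum over $v$.

In type (E), take
$$p_v(y)=o_v(\infty,y)+o_{\bar v}(\infty,y),\qquad\varphi_v=o_{\bar v}(x,y)-p_v(y).$$
It remains to show that $\mathbb E\,o(\infty,y)\lesssim H$. For distinct $y_1,y_2,y_3$ in a fibre at $x$, inversion gives $m(\infty y_1|y_2y_3)=m(xy_1|y_2y_3)$. Therefore
$$o(\infty,y_1)\le o(y_1,y_2)+o(y_1,y_3)+o(x,y_1)+o(y_2,y_3).$$
Average over three distinct uniform points in the fibre of a random rich pair, and use (2) and (8). ∎

**Lemma 10.** For $0<\tau\le1/2$ and $s>0$,
$$\Pi\{\alpha(C)<\tau,\ \mu_F(C)\le s\}\lesssim(s+\tau)\Lambda H.$$

*Proof.* Fix $v$, $x$ and a fibre $F$, on which $o_v+\varphi_v=\theta$. Apply Lemma 8(a) with $a=z_x$ and $t=\theta_+$. Averaged over $y\in F$, the cells of $\mathcal T$ with $\mu_F\le s$ contribute at most $s(\theta_++\kappa_v)$.

Since $o_v^\tau(x,y)\le\theta_++p_v(y)$, the cells outside $\mathcal T$ contribute at most
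$$\min\big(o_v^\tau(x,y),\,p_v(y)+\kappa_v\big)$$
for each $y$. Now average over all pairs, and apply Lemma 8(b) with $a=z_y$. The total at $v$ is at most
$$s\,\mathbb E(o_v+|\varphi_v|+\kappa_v)+\tau\,\mathbb E(p_v+2\kappa_v).$$
Sum over $v$, using Lemma 9 and $H\gtrsim1$. ∎

We now apply maximality to the subsystems cut out by cells.

**Lemma 11.** We have $\displaystyle\int\log\frac1{\alpha(C)}\,d\Pi\lesssim\Lambda H/\lambda$.

*Proof.* For a cell meeting both $z(X)$ and $z(Y)$, let $g_C$ be the function $g$ of the subsystem of points in $C$. Its average is at most $\Phi-\lambda\log(1/\alpha(C))$. Hence
$$\lambda\int\log\frac1\alpha\,d\Pi\le\Phi H-\int g_C\,d\Pi.\tag{11}$$

Put $h_0=\min_Xh$. By (6), $o(x,y)$ is the sum of the nonnegative functions $h(x)-h_0$ and $h(y)+h_0$. Lemma 5(a) therefore gives
$$\int g\,d\Pi=\mathbb E[g(x,y)o(x,y)]\ge(\Phi-2)H.$$
So it suffices to prove that $\int(g-g_C)\,d\Pi\lesssim\Lambda H$.

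The cell contains $\nu(y)+|Y|\beta(C\setminus\{z_y\})$ points of $Y$. The penalty thus rises by at most $\log(2+\beta(C\setminus\{z_y\})/\alpha(C))$, and
$$g-g_C\le\min\Big(\log\frac1{\mu_F(C)},B\Big)+1+\frac{\beta(C\setminus\{z_y\})}{\alpha(C)}.$$
The integral of the last term is at most $\mathbb E[o(y,y');z_y\ne z_{y'}]$ for independent $y,y'$. This is $O(H)$ by (8).

For the first term, let $1/B\le t\le1/2$. For fixed $x$ and $C$, the probability that $y\in C$ and $\mu_F(C)\le t^2$ is at most $t^2$. By Lemma 10 and (9),
$$\Pi\{\mu_F\le t^2\}\lesssim t\Lambda H+t^2\int_{\alpha\ge t}\alpha\,dm\lesssim t\Lambda H.$$
The first term therefore has integral
$$\int_0^B\Pi\{\mu_F<e^{-u}\}\,du\lesssim\Lambda H\int_0^B(e^{-u/2}+1/B)\,du\lesssim\Lambda H.$$
Substitute into (11). ∎

## 6. Equidistribution

Define
$$\delta=\frac{\Lambda}{\lambda B}.$$
If $\delta\gtrsim1$, then $B\lesssim L^{1/2}$ in type (E) and $B\lesssim L^{3/4}$ in type (M), and Theorem 4 follows. **So assume that $\delta$ is smaller than a suitable absolute constant.**

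Note that $\gamma\le1/B\le\delta$. Since $\log(1/\sqrt\gamma)=B/8$, Lemma 11 gives
$$\int_{\alpha<\sqrt\gamma}\alpha\beta\,dm\lesssim\delta H.\tag{12}$$

**Lemma 12.** For $\mu=\alpha$ and for $\mu=\mu_N$,
$$\mathbb E_*\int(|\mu_F-\mu|-\gamma)_+^2\,dm\lesssim\delta H.\tag{13}$$
Consequently, for $\sqrt\delta\le\tau\le1/2$,
$$\mathbb E_*\int_{\max(\alpha,\mu_F)\ge\tau}\big(|\mu_F-\alpha|+|\mu_N-\alpha|\big)\,dm\lesssim\frac{\sqrt\delta}{\tau}H,\tag{14}$$
$$\sum_vn_v\,\mathbb E_*o_v^\tau(x,y)\lesssim\tau\Lambda H.\tag{15}$$

*Proof.* The measures $\mu_F$ and $\mu$ are uniform on disjoint sets, each of size at least $\gamma^{-2}/2$. By (6),
$$\int\big(\mu_F^{(2)}+\mu^{(2)}-2\mu_F\mu\big)\,dm=0.$$
For the uniform measure on $j$ points, $\mu^{(2)}=\mu^2-\mu(1-\mu)/(j-1)$.

Put $M=\max(\mu_F(C),\mu(C))$. Where $M\ge\gamma$, the integrand is at least
$$(\mu_F-\mu)^2-8\gamma M^2\ \ge\ (\mu_F-\mu)^2-16\gamma\big(\mu_F^{(2)}+\mu^{(2)}\big).$$
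Where $M<\gamma$, it is at least $-2\mu_F\mu$. By (2), (9) and (12),
$$\mathbb E_*\int_{M<\gamma}\mu_F\mu\,dm\le4\int_{\alpha<\sqrt\gamma}\alpha\beta\,dm+\gamma^2m\{\alpha\ge\sqrt\gamma\}\lesssim\delta H.$$
Together with (8), this gives $\mathbb E_*\int_{M\ge\gamma}(\mu_F-\mu)^2\,dm\lesssim\delta H$, which implies (13).

By the triangle inequality, Cauchy–Schwarz, (9) and (13), the left side of (14) is $O(\sqrt\delta H/\tau+\gamma H/\tau^2)$. Since $\gamma\le\delta\le\tau\sqrt\delta$, this proves (14).

For (15), Lemma 10 handles the cells with $\mu_F\le2\tau$. If $\alpha<\tau$ and $\mu_F>2\tau$, then $\mu_F-\alpha-\gamma\ge\mu_F/4$, so
$$\mu_F\le8(\mu_F-\alpha-\gamma)^2/\tau.$$
By (13), these cells contribute $O(\delta H/\tau)=O(\tau H)$. ∎

**Lemma 13.** We have $H\lesssim R$.

*Proof.* By (6), (7) and Lemma 5(b), the pairs that are not rich carry $\Pi$-mass at most $10\varepsilon H$.

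If $\beta(C)>3/4$, then $\mathbb E_*\mu_F(C)>0.7$, whereas $\alpha(C)\le1/2$. By (13) and Jensen's inequality, such cells have measure $O(\delta H)$.

So the triples with $(x,y)$ rich and $\beta(C)\le3/4$ have $\Pi$-mass at least $H/2$. For each such triple, independent $x',y'$ lie outside $C$ and complete a good quadruple with probability at least $1/8-15\varepsilon-3\gamma^2\ge1/10$. By (4) and (5),
$$H/20\le\mathbb E[m(xy|x'y');\ \text{good}]\le R+O(1).$$
Finally, $R\gtrsim1$ by Lemma 7. ∎

## 7. Proof of Theorem 4

Call a function *additive* if it is a function of $x$ plus a function of $y$. The operator $\Delta$ annihilates additive functions. We bound $R$ from above by showing that $o_v$ is nearly additive at the individual places.

### 7.1. Type (E)

Put $\tau=\delta^{1/6}$. Let $\chi:[0,1]\to[0,1]$ be $\tau^{-1}$-Lipschitz and symmetric about $1/2$, with $\chi=0$ on $[0,\tau]$ and $\chi=1$ on $[2\tau,1/2]$. For $\mu=\alpha$, or $\mu=\mu_F$ with $F$ the fibre of a rich pair, define
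$$Q_v^\mu(a,b)=\int\chi(\mu(C))\,(1_C(a)-\mu(C))\,(1_C(b)-\mu(C))\,dm_v.$$
This is finite by (9). The integrand is unchanged when $C$ is replaced by its complement. So the inversion (10) gives
$$Q_v^{\mu_F}(x,y)=Q_{\bar v}^{\mu_F}(\infty,y).$$

As a function of $\mu(C)$, the integrand is $O(1/\tau)$-Lipschitz and vanishes on $[0,\tau]$. By (14), we may replace $\mu_F$ by $\alpha$ on both sides, obtaining
$$\sum_vn_v\,\mathbb E_*\big|Q_v^\alpha(x,y)-Q_{\bar v}^\alpha(\infty,y)\big|\lesssim\sqrt\delta\,H/\tau^2.$$

The term $Q_{\bar v}^\alpha(\infty,y)$ depends only on $y$. Up to an additive function, $o_v(x,y)-Q_v^\alpha(x,y)$ lies between $0$ and $o_v^{2\tau}(x,y)$. By (15) and Lemma 13,
$$H\lesssim R\lesssim(\tau+\sqrt\delta/\tau^2)H\lesssim\delta^{1/6}H.$$
This is impossible for small $\delta$. Hence $\delta\gtrsim1$, and $B\lesssim L^{1/2}$.

### 7.2. Type (M)

Here we compare a function of $y$ with a function of the fibre. Their difference has nearly zero mean conditionally on either side, and this forces the difference to be small.

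Put $\tau=\delta^{1/4}$ and define
$$\psi_v(x,y)=o_v^\tau(x,y)+\int_{\alpha\ge\tau}(1_C(x)-\alpha)(1_C(y)-\alpha)\,dm_v.$$
With $A_v(a)=\int_{\alpha\ge\tau}\alpha\,1_C(a)\,dm_v$, we have
$$\psi_v=o_v-A_v(x)-A_v(y)+\text{const}.$$
In particular, $\Delta\psi_v=\Delta o_v$.

Put $u_v(y)=\varphi_v(y)+A_v(y)$. By Lemma 9, $u_v+\psi_v$ depends only on $(x,F)$. Since $\sum_vn_v\mathbb EA_v(y)\le H$, that lemma also gives
$$\sum_vn_v\,\mathbb E_*|u_v|\lesssim\Lambda H.\tag{16}$$

Let
$$\eta_v=\mathbb E_*\big|\mathbb E_*[\psi_v\mid x,F]\big|+\mathbb E_*\big|\mathbb E_*[\psi_v\mid y]\big|.$$
In the integral defining $\psi_v$, the first conditioning replaces $1_C(y)$ by $\mu_F(C)$. The second replaces $1_C(x)$ by $\mu_N(C)$. By (14) and (15),
$$\sum_vn_v\eta_v\lesssim(\tau\Lambda+\sqrt\delta/\tau)H\lesssim\Lambda\delta^{1/4}H.\tag{17}$$

For every real $t$,
$$\mathbb E_*\Big[\psi_v\big(1_{\{u_v+\psi_v>t\}}-1_{\{u_v>t\}}\big)\Big]\le\eta_v,$$
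because the first indicator depends only on $(x,F)$ and the second only on $y$. Apart from endpoints, the expression in brackets equals $|\psi_v|$ when $t$ lies between $u_v$ and $u_v+\psi_v$, and vanishes otherwise. Integrating over $|t|\le2U$ gives, for every $U>0$,
$$\mathbb E_*\big[\min(|\psi_v|,U)^2;\ |u_v|\le U\big]\le4U\eta_v.\tag{18}$$

Now put $\sigma=\delta^{1/20}$ and $S_v=m_v\{\alpha\ge\sigma\}$. By (9), $\sum_vn_vS_v\lesssim H/\sigma^2$. Apply (18) with $U=S_v/\sigma$, and use Markov's inequality for the event $|u_v|>U$. This yields
$$\mathbb E_*\min(|\psi_v|,S_v)\le\sigma\,\mathbb E_*|u_v|+2\sqrt{S_v\eta_v/\sigma},$$
which also holds when $S_v=0$. By (16), (17) and Cauchy–Schwarz,
$$\sum_vn_v\,\mathbb E_*\min(|\psi_v|,S_v)\lesssim\sigma\Lambda H+H\sqrt{\Lambda\delta^{1/4}/\sigma^3}\lesssim\sigma\Lambda H.\tag{19}$$

The cells with $\alpha\ge\sigma$ contribute at most $S_v$ in absolute value to the integral in (5). Hence
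$$|\Delta o_v|\le\min(|\Delta\psi_v|,S_v)+|\Delta o_v^\sigma|.$$
Expand each $\Delta$ on the right into its four terms, and average over good quadruples. By (19), (15) and Lemma 13,
$$H\lesssim R\lesssim\sigma\Lambda H.$$
Thus $1\lesssim\Lambda^{20}\delta=\lambda^{-43}/B$. Since $\lambda=\varepsilon B/L$, we conclude that $B^{44}\lesssim L^{43}$. This completes the proof of Theorem 4, and hence of Theorems 1–3. ∎
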